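# The X-ray transform on simple manifolds: the Mazzeo–Monard conjecture and sharp Keldysh–Sobolev estimates

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the weighted normal operator $I_0^\sharp\mathbf t^{-2\gamma-1}I_0\varrho^\gamma$ is an isomorphism of $C^\infty(M)$ on every simple manifold, in every dimension and for every $\gamma>-1$. This was conjectured by Mazzeo and Monard. We also determine its exact mapping properties at every Sobolev order, in scales built from a Keldysh operator. Invertible matrix weights are allowed whenever the weighted transform is injective. As a consequence, the non-Abelian X-ray transform on any simple surface satisfies a two-sided Lipschitz estimate.

## 1. Introduction

Let $(M,g)$ be a simple manifold of dimension $n\ge2$: compact, connected and non-trapping, with strictly convex boundary and no conjugate points. Let $\pi:SM\to M$ be the unit sphere bundle, $\varphi_t$ the geodesic flow, $X$ its generator and $\tau$ the exit time. On $\partial SM$ let $\mu$ be the inward normal component of the velocity, and put $\partial_+SM=\{\mu\ge0\}$. For $W\in C^\infty(SM;\mathbb C^{d\times d})$ set
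$$I_Wf=\int_0^\tau (W\pi^*f)\circ\varphi_t\,dt\quad\text{on }\partial_+SM,\qquad I_W^\sharp w(x)=\int_{S_xM}W^*w^\sharp\,dS,$$
where $w^\sharp$ extends $w$ as a constant along geodesics. The weight $W=1$ gives the usual transform $I_0$ and backprojection $I_0^\sharp$.

Let $A_-w$ be the extension of $w$ to $\partial SM$ that is odd under the scattering relation $\alpha$. A boundary defining function (bdf) $\mathbf t$ of $\partial_+SM$ is an *$\alpha$-bdf* if $A_-\mathbf t$ is smooth. An example is $\tau$.

**Conjecture** (Mazzeo–Monard [MM]). *Let $\varrho$ be a bdf of $M$ and $\gamma>-1$. There is an $\alpha$-bdf $\mathbf t$ such that $I_0^\sharp\mathbf t^{-2\gamma-1}I_0\varrho^\gamma$ is an isomorphism of $C^\infty(M)$.*

Monard's survey [M2] also asks for spaces in which $I_0$ and $I_0^\sharp$ have sharp estimates up to the boundary. On the Euclidean disk such spaces come from Keldysh operators $\mathcal L_\gamma$. Monard and Zou [MZ] study these operators as a step toward general surfaces.

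### Previous results

- The conjecture holds for $\gamma=-1/2$ (Monard–Nickl–Paternain [MNP1]). In that case the weight $\mathbf t$ is absent, the operator extends across $\partial M$, and the transmission calculus applies.
- It holds on simple geodesic disks of constant curvature, for $\gamma=0$ (Monard [M1]) and for all $\gamma>-1$ (Mishra–Monard–Zou [MMZ]). These proofs use explicit singular value decompositions. Sharp Sobolev estimates of all orders on these disks are in [M1].
- On the Euclidean disk, with $\gamma=0$, the isomorphism property and sharp stability extend to compactly supported skew-symmetric attenuations [MNP2, BN].
- Sharp $L^2$–$H^{1/2}$ stability, with suitably chosen $H^{1/2}$ norms, was proved by Assylbekov–Stefanov [AS] on simple manifolds and by Paternain–Salo [PS1] in non-positive curvature.

To my knowledge, the conjecture was otherwise open.

### New results

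Identify $M$, by any diffeomorphism, with the closed unit ball $B\subset\mathbb R^n$. Put $\rho=1-|x|^2$ and $L^2_\gamma=L^2(B,\rho^\gamma dx)$, and let
$$L=-\rho^{-\gamma}\sum_{i,j}\partial_i\,\rho^\gamma(\delta_{ij}-x_ix_j)\partial_j+(\gamma+n/2)^2 .$$
For $n=2$ this is the operator $\mathcal L_\gamma$ of [MZ].

Let $\mathcal P_m$ be the space of polynomials of degree at most $m$ that are orthogonal in $L^2_\gamma$ to all polynomials of degree less than $m$. Since $L$ is symmetric on $C^\infty(B)$ and does not raise degrees, it preserves $\mathcal P_m$. Inspecting top-degree terms shows that it acts there as $(m+\gamma+n/2)^2$.

Split $\mathcal P_m=\bigoplus_{0\le k\le m/2}\mathcal P_{m,k}$, where the top-degree part of an element of $\mathcal P_{m,k}$ is $|x|^{2k}$ times a harmonic polynomial. Set
$$\Lambda_{m,k}=\frac1{m+1}\times\begin{cases}\big(\frac{k+1}{m+1}\big)^\gamma & n=2\text{ or }\gamma<0,\\[2pt] 1+\log\frac{m+1}{k+1}& n\ge3,\ \gamma=0,\\[2pt] 1& n\ge3,\ \gamma>0.\end{cases}$$
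For $s\in\mathbb R$, define $\widetilde H^s$ and $H^s_\pm$ as the completions of the polynomials $f=\sum f_{m,k}$ in the norms
$$\|f\|^2_{\widetilde H^s}=\sum(m+1)^{2s}\|f_{m,k}\|^2_{L^2_\gamma},\qquad \|f\|^2_{H^s_\pm}=\sum(m+1)^{2s}\Lambda_{m,k}^{\pm1}\|f_{m,k}\|^2_{L^2_\gamma}.$$
Thus $\widetilde H^s$ is the Sobolev scale of $L$.

Call $W$ *admissible* if it is pointwise invertible and $I_W$ is injective on $C^\infty(M;\mathbb C^d)$. The weight $W=1$ is always admissible, by Mukhometov's theorem (see [PSU]).

**Theorem 1.** *Let $(M,g)$ be simple, $\gamma>-1$ and $W$ admissible. Let $\varrho$ be any bdf and $\mathbf t$ any $\alpha$-bdf, and put $N=I_W^\sharp\mathbf t^{-2\gamma-1}I_W\varrho^\gamma$.*

*(a) $N$ is an isomorphism of $C^\infty(M;\mathbb C^d)$.*

*(b) $N$ extends to an isomorphism $H^s_+\to H^s_-$ for every $s\in\mathbb R$.*

*(c) $N$ is an isomorphism $\widetilde H^s\to\widetilde H^{s+1}$ for all $s$ if and only if either $n=2$ and $\gamma=0$, or $n\ge3$ and $\gamma>0$.*

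*For $W=1$ one may also take $\mathbf t=\mu$.*

In particular, $I_0^\sharp\mu^{-1}I_0:\widetilde H^s\to\widetilde H^{s+1}$ is an isomorphism on every simple surface.

**Theorem 2.** *In the same setting, let $\gamma=0$ and $s\ge0$. Then*
$$\|A_-I_Wf\|_{H^s(\partial SM)}\asymp\|f\|_{H^s_+},$$
*and $I_W^\sharp\mathbf t^{-1}$ maps $\{w:A_-w\in H^s(\partial SM)\}$ boundedly onto $H^s_-$. For surfaces, $H^s_\pm=\widetilde H^{s\mp1/2}$.*

For a matrix field $\Phi$ on $M$, the non-Abelian X-ray transform $C_\Phi$ assigns to each geodesic the final value of the solution of $\dot U+\Phi U=0$, $U(0)=\mathrm{Id}$.

**Corollary 3.** *Let $M$ be a simple surface and $\gamma=0$. Uniformly for $\Phi,\Psi$ in a bounded subset of $C^\infty(M;\mathbb C^{d\times d})$,*
$$\|C_\Phi-C_\Psi\|_{L^2(\partial_+SM)}\asymp\|\Phi-\Psi\|_{\widetilde H^{-1/2}},$$
*where $\partial_+SM$ carries the Sasaki measure.*

### Method and tools

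Any two points of $B$ lie on a Euclidean chord. We use this to write the quadratic form of $N$ as an integral over Euclidean chords, with an amplitude that is smooth in the normalized positions of the two points. (Normalized parameters along geodesics were used in [MNP2, MM].) A polynomial inequality shows that all such forms are dominated by the Euclidean one. This class of forms admits a Gårding inequality and is stable under commutators with vector fields tangent to $\partial B$.

Normal regularity comes from an approximate intertwining with $L$, which extends the exact intertwining on the disk [M1, MMZ]. We conclude by regularization, in the spirit of Kohn–Nirenberg [KN].

We use basic facts about simple manifolds and Santaló's formula [PSU], Markov's polynomial inequality, and Whitney's theorem that a smooth even function of $\eta$ is a smooth function of $\eta^2$. We also use the following fact [FSU, §4].

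**(Ψ)** If $R\in C_c^\infty(\mathbb R^n\times S^{n-1}\times\mathbb R)$, then $u\mapsto\iint R(x,\omega,r)u(x+r\omega)\,dr\,d\omega$ is a classical pseudodifferential operator of order $-1$. Its principal symbol is $2\pi\int R(x,\omega,0)\delta(\omega\cdot\xi)\,d\omega$. In particular, it has order $-2$ if $R|_{r=0}=0$.

Throughout, $\beta=\gamma+\frac12$ and $\gamma_+=\max(\gamma,0)$. The functions $f,\psi$ are smooth on $B$.

## 2. The Euclidean ball

The oriented chords of $B$ form the compact manifold with boundary
$$\mathcal C=\{\ell=(\omega,p,q):\ |\omega|=1,\ p\perp\omega,\ q\ge0,\ |p|^2+q^2=1\}.$$
The points of $\ell$ are $x=p+q\theta\omega$ with $|\theta|\le1$, and $\rho(x)=q^2(1-\theta^2)$.

Let $d\omega$ be the uniform probability measure, and choose $c_\gamma$ so that $d\sigma=c_\gamma^{-1}(1-\theta^2)^\gamma d\theta$ is a probability measure. For fixed $\omega$ we have $\rho^\gamma dx=c_\gamma q^{2\beta}dp\,d\sigma$. Put $d\ell=c_\gamma q^{2\beta}dp\,d\omega$.

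Let $C_j$ be the orthonormal (Gegenbauer) polynomials of $d\sigma$, with $C_0=1$, and set
$$f_j(\ell)=\int f(p+q\theta\omega)C_j(\theta)\,d\sigma .$$
For fixed $\omega$, the formula $\Pi_{\omega,j}f=f_j(\ell)C_j(\theta)$ defines an orthogonal projection of $L^2_\gamma$. With $t=x\cdot\omega$, it sends a monomial $p^at^i$ to a multiple of $p^aq^iC_j(t/q)$. The multiple vanishes unless $i-j$ is even and nonnegative. So $\Pi_{\omega,j}$ maps polynomials to polynomials without raising degree, and hence preserves $\mathcal P_m$. Define
$$E_j=\int\Pi_{\omega,j}\,d\omega,\qquad E=E_0,\qquad\text{so that}\quad\langle E_jf,f\rangle=\int_{\mathcal C}|f_j|^2d\ell .$$
Up to a constant, $E$ is the Euclidean normal operator. Spectral computations of this kind go back to [Lo, Ma]. We give a short derivation of what we need.

**Lemma 4.** *$E$ acts on $\mathcal P_{m,k}$ as a scalar $\lambda_{m,k}\asymp\Lambda_{m,k}$.*

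*Proof.* For fixed $m$, the $\mathcal P_{m,k}$ are inequivalent irreducible $O(n)$-modules, so $E$ is scalar on each. Only even powers of $q$ survive the $\theta$-integration, and $q^2=1-|p|^2$. Hence $E$ acts on top-degree parts by
$$F\longmapsto\iint F(p+i|p|\theta\omega)\,d\sigma\,d\omega,\qquad p=x-(x\cdot\omega)\omega .$$
Put $l=m-2k$ and $\nu=(n-2)/2$. Take $F=|x|^{2k}Y$, where $Y$ is the zonal harmonic of degree $l$ with pole $e$ and $Y(e)=1$. We evaluate at $x=e$.

Write $\omega=e\sin\phi+e'\cos\phi$, with $e'\perp e$ a unit vector. The angle $\phi\in[-\frac\pi2,\frac\pi2]$ has density proportional to $\cos^{2\nu}\phi$. On the span of $e,e'$, with $z_\pm=x\cdot e\pm i\,x\cdot e'$, the Fourier expansion of Gegenbauer polynomials gives
$$F=\sum_{j=0}^lc_{l,j}\,z_+^{k+j}z_-^{k+l-j},\qquad c_{l,j}=\binom lj\frac{(\nu)_j(\nu)_{l-j}}{(2\nu)_l}.$$
For $n=2$, the coefficients are understood as limits as $\nu\to0$. They are then concentrated on $j\in\{0,l\}$ and sum to $1$.

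At the point $p+i|p|\theta\omega$ we have $z_\pm=e^{\mp i\phi}(1\mp\theta)\cos\phi$. Use the beta integral in $\theta$, and Cauchy's formula
$$\int_{-\pi/2}^{\pi/2}\cos^{a+b}\phi\;e^{i(a-b)\phi}d\phi=\frac{\pi\,\Gamma(a+b+1)}{2^{a+b}\,\Gamma(a+1)\Gamma(b+1)}.$$
The result is
$$\lambda_{m,k}=C_{n,\gamma}\frac{\Gamma(m+2\nu+1)}{\Gamma(m+2\gamma+2)}\sum_{j=0}^lc_{l,j}\frac{\Gamma(k+j+\gamma+1)\,\Gamma(k+l-j+\gamma+1)}{\Gamma(k+j+\nu+1)\,\Gamma(k+l-j+\nu+1)} .$$
For $n=2$, Stirling's formula gives the claim. For $n\ge3$, it gives, using the symmetry $j\leftrightarrow l-j$,
$$(m+1)\lambda_{m,k}\asymp\frac{(m+1)^{\nu-\gamma}}{(l+1)^\nu}\sum_{0\le j\le l/2}(j+1)^{\nu-1}(k+j+1)^{\gamma-\nu}.$$
If $l\le2k$, then $k+1\asymp m+1$ and the right side is $\asymp1$. If $l>2k$, then $l+1\asymp m+1$ and the right side is comparable to
$$(m+1)^{-\gamma}\Big[(k+1)^\gamma+\sum_{k<j\le l/2}(j+1)^{\gamma-1}\Big].$$
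This gives the three cases. ∎

We write $\|f\|_\pm^2=\langle E^{\pm1}f,f\rangle$. These norms are dual to each other and equivalent to those of $H^0_\pm$. Note that $\lambda_{m,k}\to0$ as $m\to\infty$, uniformly in $k$, and that $\lambda_{m,k}\gtrsim(m+1)^{-1-\gamma_+}$. Consequently, as Fréchet spaces,
$$\bigcap_s\widetilde H^s=\bigcap_sH^s_\pm=C^\infty(B).\tag{2.1}$$
Indeed, smooth functions have rapidly decreasing components, by the symmetry of $L$. Conversely, Markov's inequality on $B$ bounds each $C^j$ norm of a polynomial of degree $m$ by a power of $m+1$ times its $L^2_\gamma$ norm.

The next inequality is the key estimate. It says that chord averages control all higher chord moments, with no loss of regularity.

**Proposition 5.** *For all $j$, $\displaystyle\int_{\mathcal C}|f_j|^2d\ell\le C(1+j)^{2+2\gamma_+}\|f\|_+^2$.*

*Proof.* First let $n=2$, and fix $m$ and $\omega$. Let $Z_0,\dots,Z_m$ be an orthonormal basis of $\mathcal P_m$ with top-degree parts proportional to $z^a\bar z^{m-a}$. The rotation generator $\Omega$ has distinct eigenvalues $i(2a-m)$ on this basis. Since $E_j$ is the average of the rotated copies of $\Pi_{\omega,j}$, it is diagonal, with eigenvalues $\|\Pi_{\omega,j}Z_a\|^2$. For $j=0$ these are $w_a=\lambda_{m,\min(a,m-a)}>0$.

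The space $F_j=\bigoplus_{i\le j}\Pi_{\omega,i}\mathcal P_m$ consists of the elements of $\mathcal P_m$ of degree at most $j$ in $t=x\cdot\omega$. Top-degree parts show that $\dim F_j\le j+1$. So $F_0$ is spanned by a unit vector $e_0$, and $|\langle e_0,Z_a\rangle|^2=w_a$.

The operator $\Omega$ raises the degree in $t$ by at most one, so $e_0,\Omega e_0,\dots,\Omega^je_0\in F_j$. For $j\le m$ these vectors are independent, by the Vandermonde determinant, and therefore span $F_j$. Thus $\Pi_{\omega,j}\mathcal P_m$ is one-dimensional for $j\le m$ and zero for $j>m$. For $j\le m$ it is spanned by a unit vector obtained by applying to $e_0$ a polynomial in $\Omega$ of degree at most $j$. Hence there is a polynomial $S$ of degree at most $j$ with
$$\|\Pi_{\omega,j}Z_a\|^2=|S(a)|^2w_a,\qquad\sum_a|S(a)|^2w_a=1.$$

It remains to show that $|S(a)|^2\lesssim j^{2+2\gamma_+}$ for $j\ge1$. By Lemma 4, any set of $K\ge1$ indices has total weight $\gtrsim(K/(m+1))^{1+\gamma_+}$. For $\gamma>0$, this uses that at least half of these indices satisfy $\min(a,m-a)+1\ge K/4$.

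If $m\le8j^2$, the case $K=1$ gives the bound. Otherwise, Markov's inequality gives $|S'|\le2j^2m^{-1}\max|S|$ on $[0,m]$. Thus $|S|\ge\frac12\max|S|$ on an interval of length $m/(4j^2)$. This interval contains at least $m/(8j^2)$ integers, whose total weight is $\gtrsim j^{-2-2\gamma_+}$. The bound follows.

Now let $n\ge3$. Fix a linear 2-plane $\Pi$ and $y\in\Pi^\perp$ with $|y|<1$. The slice $B\cap(y+\Pi)$ is a disk. The half-length $q$ and the parameter $\theta$ are intrinsic to a chord, and both sides of the planar inequality scale in the same way. So that inequality holds on every slice with the same constant. Integrating over $y$ gives the desired inequality with $\omega$ restricted to the unit circle of $\Pi$. Finally, average over $\Pi$. ∎

## 3. Chord forms

On $\mathcal Z=\mathcal C\times[-1,1]^2$ put
$$x=p+q\theta\omega,\qquad x'=p+q\theta'\omega,\qquad r=q(\theta'-\theta).$$
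For $A\in C^\infty(\mathcal Z;\mathbb C^{d\times d})$ define the *chord form*
$$\begin{aligned}Q_A(f,\psi)&=\int_{\mathcal Z}Af(x')\cdot\overline{\psi(x)}\;d\sigma(\theta)\,d\sigma(\theta')\,d\ell\\&=c_\gamma^{-1}\int_{x,\,x+r\omega\in B} q^{-2\beta}A\,(\rho^\gamma f)(x+r\omega)\cdot\overline{(\rho^\gamma\psi)(x)}\;dr\,d\omega\,dx .\end{aligned}\tag{3.1}$$
Thus $Q_1(f,f)=\|f\|_+^2$.

**Lemma 6.** *There are constants $C$ and $K$, independent of $A$, such that*
$$|Q_A(f,\psi)|\le C\sup_\ell\|A(\ell,\cdot,\cdot)\|_{C^K}\,\|f\|_+\|\psi\|_+ .$$
*The supremum may be restricted to chords meeting $\operatorname{supp}f$.*

*Proof.* Expand $A=\sum A_{ij}(\ell)C_i(\theta)C_j(\theta')$, so that $Q_A(f,\psi)=\sum\int A_{ij}f_j\cdot\overline{\psi_i}\,d\ell$. The Gegenbauer operator
$$D_\theta=-(1-\theta^2)^{-\gamma}\partial_\theta(1-\theta^2)^{\gamma+1}\partial_\theta$$
is symmetric on $C^\infty[-1,1]$ for $d\sigma$, with eigenvalues $j(j+2\gamma+1)$. Repeated integration by parts gives, for $K$ large,
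$$|A_{ij}(\ell)|\lesssim\big((1+i)(1+j)\big)^{-3-\gamma_+}\|A(\ell,\cdot,\cdot)\|_{C^K}.$$
Apply Cauchy–Schwarz and Proposition 5, and sum. ∎

Define the weak norm $|f|_{\rm w}=\|1_B\rho^\gamma f\|_{H^{-1}(\mathbb R^n)}$. The trace theorem on concentric spheres gives $\int_B\rho^\gamma|u|\lesssim\|u\|_{H^1}$. So $|f|_{\rm w}$ is finite, and $1_B\rho^\gamma f$ pairs with $H^1$ by an absolutely convergent integral.

**Lemma 7.** *Suppose that $R\in C^\infty(\mathcal Z)$ vanishes on $\{\theta=\theta'\}$, and let $\delta>0$. Then*
$$|Q_R(f,f)|\le C\sup_\ell\|R(\ell,\cdot,\cdot)\|_{C^K}\,\|f\|_+^2+C_{R,\delta}|f|_{\rm w}^2 .$$
*Here the supremum is over chords with $q\le\delta$ that meet $\operatorname{supp}f$, and $C$ is independent of $R$ and $\delta$.*

*Proof.* Let $0\le\chi(q)\le1$ be smooth, equal to $1$ near $0$ and supported in $q\le\delta$. Lemma 6 handles $\chi R$.

Where $q>0$, the variables $(x,\omega,r)$ are smooth coordinates on $\mathcal Z$. So $q^{-2\beta}(1-\chi)R=rR_1(x,\omega,r)$, where $R_1$ extends to a smooth compactly supported function. By (Ψ), the corresponding operator in (3.1) has order $-2$, and therefore maps $H^{-1}$ to $H^1$. ∎

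Let $V_i=\partial_i-x_i\,x\cdot\partial$. These fields are tangent to $\partial B$ and generate all tangent fields over $C^\infty(B)$. Indeed, if $Y\cdot x=\phi\rho$, then $Y=\sum(Y_i+\phi x_i)V_i$. The formal adjoint in $L^2_\gamma$ is $V_i^*=-V_i+\phi_i$ with $\phi_i$ smooth, and there are no boundary terms.

**Lemma 8.** *For each $A$ and $i$ there is $A'\in C^\infty(\mathcal Z)$ such that*
$$Q_A(f,V_i^*\psi)=Q_A(V_if,\psi)+Q_{A'}(f,\psi).$$

*Proof.* Let $\mathbf e_i$ be the $i$th coordinate vector. Define a vector field $\widetilde V$ by
$$\dot\omega=-\omega_ip,\qquad\dot p=\mathbf e_i-p_ip-\omega_iq^2\omega,\qquad\dot q=-p_iq,$$
$$\dot\theta=\omega_iq(1-\theta^2),\qquad\dot\theta'=\omega_iq(1-\theta'^2).$$
It preserves the constraints defining $\mathcal C$ and is tangent to every boundary face of $\mathcal Z$. Direct differentiation gives $\dot x=\mathbf e_i-x_ix$ and $\dot x'=\mathbf e_i-x_i'x'$. Thus $\widetilde V$ lifts $V_i$ through both $x$ and $x'$.

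The measure on $\mathcal Z$ is a smooth positive density times $q^{2\beta+1}(1-\theta^2)^\gamma(1-\theta'^2)^\gamma$. All exponents exceed $-1$. By tangency, the divergence of $\widetilde V$ for this measure is smooth, and integration by parts has no boundary terms. Therefore
$$Q_A(V_if,\psi)+Q_A(f,V_i\psi)=-Q_{\widetilde VA+(\operatorname{div}\widetilde V)A}(f,\psi).$$
Now use $V_i^*=-V_i+\phi_i$. ∎

## 4. The energy estimate on a simple manifold

### The space of geodesics

We use coordinates adapted to the fold structure found in [PU]. Extend $g$ smoothly past $\partial B$. Choose $\delta_0$ so small that $M_1=\{\rho\ge-\delta_0\}$ is simple and $X^2\rho<0$ on
$$\mathcal S=\{X\rho=0,\ |\rho|<\delta_0\}\subset SM_1.$$
This hypersurface is transversal to $X$. Parametrize it by $(h,\zeta)\in(-\delta_0,\delta_0)\times S\partial M$, with $h=\rho|_{\mathcal S}$.

Along a geodesic through $\mathcal S$, the function $\rho$ has a single critical point, a nondegenerate maximum. Extend $h$ and $\zeta$ as constants along these geodesics. The Morse lemma with parameters gives a smooth function $\eta$ with
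$$\rho=h-\eta^2,\qquad X\eta>0.\tag{4.1}$$
Both $(h,\eta,\zeta)$ and $(\rho,\eta,\zeta)$ are coordinates near $S\partial M$. Since $d\rho(v)=X\rho=-2\eta X\eta$, the differential of $\eta$ along the fibres of $\pi$ is nonzero near $S\partial M$.

The oriented geodesics of $M_1^\circ$ form a smooth manifold, onto which $SM_1^\circ$ projects by a submersion. Let $G$ be the set of those meeting $M$. Each meets $M$ in an interval, because $\rho$ has no nonpositive local minimum along it. So $G$ is in bijection with $\partial_+SM$. It is a compact manifold with boundary, with coordinates $(h,\zeta)$, $h\ge0$, near $\partial G$. Extend $h$ from a neighbourhood of $\partial G$ to a bdf of $G$.

By Santaló's formula, $dS\,dV_g=dt\,dG$ for a smooth positive density $dG$ on $G$. On $\partial_+SM$ this density is $\mu$ times the Sasaki measure.

On $\partial SM$ near $S\partial M$ the coordinates are $(\eta,\zeta)$. There $\partial_+SM=\{\eta\le0\}$ and $\alpha(\eta,\zeta)=(-\eta,\zeta)$. By Whitney's theorem, every $\alpha$-bdf has the form
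$$\mathbf t=\phi\sqrt h,\qquad 0<\phi\in C^\infty(G).\tag{4.2}$$

For $b\in C^\infty(SM;\mathbb C^{d\times d})$ define
$$J_bf=h^{-\beta}I_b(\rho^\gamma f).$$
Norms and inner products on $G$ are those of $L^2(G,h^\beta dG)$. The adjoint is $J_b^*=(dV_g/dx)\,I_b^\sharp$, which maps $C^\infty(G)$ to $C^\infty(B)$.

### Reduction to chord forms

**Proposition 9.** *For all smooth weights $a,b$, the form $\langle J_bf,J_a\psi\rangle$ is a chord form $Q_A(f,\psi)$. Moreover,*
$$\|J_bf\|\lesssim\|b\|_{C^K}\|f\|_+,\qquad\|J_b^*w\|_-\lesssim\|b\|_{C^K}\|w\|.\tag{4.3}$$

*Proof.* By Santaló's formula, the form equals
$$\int h^{-\beta}\,a(x,v)^*\,b(\varphi_t(x,v))\,(\rho^\gamma f)(\exp_xtv)\cdot\overline{(\rho^\gamma\psi)(x)}\;dt\,dS\,dV_g .$$
By simplicity, $\exp_x^{-1}(x+r\omega)=r\,\xi(x,\omega,r)$, with $\xi$ smooth and nonzero and $\xi(x,\omega,0)=\omega$. The substitution $v=\xi/|\xi|_g$, $t=r|\xi|_g$ is a diffeomorphism: its inverse is constructed in the same way from $\exp_x$. We obtain (3.1) with
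$$A=\mathcal J\,a(x,v)^*\,b(\varphi_t(x,v))\,(h/q^2)^{-\beta},\tag{4.4}$$
where $\mathcal J>0$ is a constant times the Jacobian. Each of $\mathcal J,v,t,h$ is a smooth function of $(x,\omega,r)$, hence smooth on $\mathcal Z$.

It remains to show that $h/q^2$ is smooth and positive on $\mathcal Z$. Both $h$ and $q$ vanish exactly when $x=x'\in\partial B$ and $\omega$ is tangent to $\partial B$. So only small $q$ needs attention. Put
$$\kappa=\kappa(p,\omega)=-\tfrac12(\nabla^2_g\rho)_p(\omega,\omega).$$
By strict convexity, $\kappa$ has a positive lower bound for small $q$.

The geodesic $c(y)=\exp_x((y-q\theta)\xi)$ passes through $x$ at $y=q\theta$ and through $x'$ at $y=q\theta'$. For $y=O(q)$ we have $(\rho\circ c)''=-2\kappa+O(q)$. The function $\rho(c(y))-(q^2-y^2)$ vanishes at $q\theta$ and $q\theta'$, doubly if these coincide. The interpolation remainder formula therefore gives, for bounded $u$,
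$$\rho(c(qu))=q^2\big[1-u^2+(1-\kappa)(u-\theta)(u-\theta')\big]+O(q^3).$$
The bracket is a strictly concave quadratic in $u$, with bounded vertex. So $\rho\circ c$ has a local maximum at some $y=O(q)$, and its value there is $h$. Hence $h=q^2H+O(q^3)$, where
$$H=1+(1-\kappa)\theta\theta'+\frac{(1-\kappa)^2(\theta+\theta')^2}{4\kappa}\tag{4.5}$$
is the maximum of the bracket.

The bracket equals $1-\theta^2$ at $u=\theta$ and $1-\theta'^2$ at $u=\theta'$. It is therefore positive somewhere, unless possibly $\theta=\theta'=\pm1$. In that case it vanishes at $\theta$ with derivative $\mp2$, so again it is positive somewhere. Thus $H>0$. Since $h$ is smooth on $\mathcal Z$, Taylor's theorem shows that $h/q^2$ is smooth and positive.

Lemma 6 and duality give (4.3). ∎

**Lemma 10.** *If $W$ is admissible, then $|f|_{\rm w}\lesssim\|J_Wf\|$.*

*Proof.* We begin with the standard argument of [SU, FSU]. Extend $W$ invertibly to $SM_1$, shrinking $M_1$ if necessary. Let $\widetilde N$ be the operator $I_W^\sharp I_W$ of $M_1$. By the substitution above and (Ψ), it is elliptic of order $-1$ in $M_1^\circ$, because $W^*W>0$.

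Let $O$ be a thin open neighbourhood of $M$. For $u\in H^{-1}$ supported in $M$,
$$\|u\|_{H^{-1}}\lesssim\|\widetilde Nu\|_{L^2(O)}+\|u\|_{H^{-2}}.$$
If $\widetilde Nu=0$ in $O$, then $u$ is smooth. Pairing with $u$ gives $I_Wu=0$, so $u=0$. By compactness of the embedding, the last term can therefore be dropped.

Take $u=1_B\rho^\gamma f$. Its transform is $h^\beta J_Wf$ on $G$ and zero elsewhere. Write $h_+^\beta$ for $h^\beta$ extended by zero off $G$. By Cauchy–Schwarz,
$$|\widetilde Nu(x)|^2\lesssim\int_{S_x}h_+^\beta\,dS\ \int_{S_x}h_+^\beta\,|(J_Wf)^\sharp|^2\,dS .$$
The first factor is bounded on $O$. This is clear if $\beta\ge0$. If $-\frac12<\beta<0$, use $\eta$ as a fibre coordinate where $h$ is small. The integral $\int_{-1}^1(\rho+\eta^2)_+^\beta d\eta$ is uniformly bounded: for $\rho\ge0$ use $\rho+\eta^2\ge\eta^2$, and for $\rho=-a^2$, $|\eta|>a>0$, use $\eta^2-a^2\ge(|\eta|-a)^2$.

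Integrating over $O$ and applying Santaló's formula gives $\|\widetilde Nu\|_{L^2(O)}\lesssim\|J_Wf\|$. ∎

**Theorem 11.** *If $W$ is admissible, then $\|J_Wf\|\asymp\|f\|_+$.*

*Proof.* The upper bound is (4.3). We prove the lower bound in three steps.

*Step 1: normalizing at a boundary point.* Let $\Theta$ be a diffeomorphism of $B$ preserving $\rho$. For the Euclidean metric one may take $h=q^2$, and then $\|J_1f\|$ is a constant times $\|f\|_+$. Apply (4.3) to the pullbacks of the Euclidean metric by $\Theta$ and $\Theta^{-1}$. This gives $\|f\circ\Theta\|_+\asymp\|f\|_+$. So we may pull back the whole problem by $\Theta$.

Given $x_0\in\partial B$, we can choose $\Theta$ to fix $x_0$ and to have any prescribed positive definite differential on $T_{x_0}\partial B$. To do so, take the time-one flow of a field tangent to the level sets of $\rho$, vanishing at $x_0$ with suitable linearization. We may therefore arrange that $\kappa(x_0,\omega)=1$ for all unit vectors $\omega\perp x_0$.

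*Step 2: the local estimate.* We show that each $x_0\in B$ has a neighbourhood such that the lower bound holds for $f$ supported there. If $x_0\in\partial B$, normalize as in Step 1.

Let $A$ be the amplitude (4.4) with $a=b=W$. On $\{\theta=\theta'\}$ it is Hermitian and at least $2c_0$, for some $c_0>0$. Put
$$S(\ell,\theta)=(A(\ell,\theta,\theta)-c_0)^{1/2},\qquad R=A-c_0-S(\ell,\theta)S(\ell,\theta').$$
Then $R$ is smooth, vanishes on $\{\theta=\theta'\}$, and
$$\|J_Wf\|^2=c_0\|f\|_+^2+\int_{\mathcal C}\Big|\int S(\ell,\theta)f(x)\,d\sigma\Big|^2d\ell+Q_R(f,f).$$

Let $f$ be supported within distance $\delta$ of $x_0$, and apply Lemma 7. If $x_0$ is interior and $\delta$ is small, no chord with $q\le\delta$ meets the support.

If $x_0\in\partial B$, consider the chords with $q=0$ and $p=x_0$. On them $(x,\omega,r)=(x_0,\omega,0)$, and $H=1$ by (4.5). So $A$ is independent of $\theta,\theta'$ there, and $R(\ell,\cdot,\cdot)=0$. The chords in Lemma 7 satisfy $q\le\delta$ and $|p-x_0|\le2\delta$, so the supremum in that lemma tends to zero with $\delta$.

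In both cases, for small $\delta$,
$$\tfrac12c_0\|f\|_+^2\le\|J_Wf\|^2+C|f|_{\rm w}^2 .$$
Lemma 10 gives the local estimate.

*Step 3: patching.* Choose finitely many real smooth functions $\chi_i$, supported in these neighbourhoods, with $\sum\chi_i^2=1$. By Lemma 6, smooth multipliers are bounded for $\|\cdot\|_+$. Hence
$$\|f\|_+^2\lesssim\sum\|\chi_if\|_+^2\lesssim\sum\|J_W\chi_if\|^2=\|J_Wf\|^2+Q_{R'}(f,f),$$
where $R'=\big(\sum\chi_i(x)\chi_i(x')-1\big)A$. This amplitude vanishes on both $\{\theta=\theta'\}$ and $\{q=0\}$. Lemma 7 gives $|Q_{R'}(f,f)|\le\varepsilon\|f\|_+^2+C_\varepsilon|f|_{\rm w}^2$ for every $\varepsilon>0$. Absorb the first term and apply Lemma 10 to the second. ∎

## 5. Commuting with the Keldysh operator

On a manifold with boundary, let $\mathrm{Diff}_b^k$ be the span, over smooth functions, of products of at most $k$ vector fields tangent to the boundary. Put
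$$\mathcal B_\rho=-4\big(\rho\partial_\rho^2+(\gamma+1)\partial_\rho\big),\qquad\mathcal B_h=-4\big(h\partial_h^2+(\beta+1)\partial_h\big).$$
Modulo $\mathrm{Diff}_b^2$, the operator $\mathcal B_\rho$ does not depend on the coordinates complementary to $\rho$. Indeed, changing them replaces $\partial_\rho$ by $\partial_\rho+Y$ with $Y\rho=0$.

In polar coordinates, $L-\mathcal B_\rho\in\mathrm{Diff}_b^2$ near $\partial B$. Since $[\mathcal B_\rho,\rho\partial_\rho]=\mathcal B_\rho$, we have, for smooth $\phi$ and tangent $V$,
$$[L,\phi]\in\mathrm{Diff}_b^1,\qquad[L,V]\in C^\infty L+\mathrm{Diff}_b^2 .\tag{5.1}$$

Give smooth functions, tangent fields and $L$ the orders $0$, $1$ and $2$. Let $\mathcal D^k$ be the span of their products of total order at most $k$. Write $V^I=V_{i_1}\cdots V_{i_{|I|}}$. By (5.1), each such product is a combination, with smooth coefficients, of *monomials* $V^IL^j$ with $|I|+2j\le k$. This reordering does not increase the number of factors $L$.

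**Lemma 12.** *In each of the scales $\widetilde H^s$, $H^s_+$ and $H^s_-$, elements of $\mathcal D^k$ map the space of index $k$ boundedly to the space of index $0$. Smooth multipliers are bounded at every real index.*

*Proof.* Multipliers are bounded on $L^2_\gamma$, on $H^0_+$ by Lemma 6, and on $H^0_-$ by duality. Next,
$$2V_i=(n+1+2\gamma)x_i-[L,x_i].$$
Multiplication by $x_i$ maps $\mathcal P_m$ into $\mathcal P_{m-1}\oplus\mathcal P_m\oplus\mathcal P_{m+1}$. Each block of $[L,x_i]$ is therefore $O(m+1)$ times the corresponding block of $x_i$. The spaces $\mathcal P_m$ are orthogonal in all our norms, so $V_i$ is bounded from index $s+1$ to index $s$. This proves the first claim.

Since $L^k\phi\in\mathcal D^{2k}$, multipliers are bounded at index $2k$. Interpolation and the dualities $(H^s_\pm)'=H^{-s}_\mp$, $(\widetilde H^s)'=\widetilde H^{-s}$ give the rest. ∎

On $G$, let $L_G$ be the differential operator of the form
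$$4\int\chi(h)\,h\,\partial_hw\cdot\overline{\partial_hw'}\;h^\beta dG,$$
where $\chi$ is a collar cutoff equal to $1$ near $0$. It is symmetric on $C^\infty(G)$ and equals $\mathcal B_h$ modulo $\mathrm{Diff}_b^2$ near $\partial G$. Define $\mathcal D^k(G)$ as above, using $L_G$.

Let $\mathbf J$ and $\mathbf J^*$ be the sets of all $J_b$ and all $J_b^*$, respectively, with $b$ smooth. A product of sets of operators denotes finite sums of products.

**Proposition 13.** *Each $J_b$ maps $C^\infty(B)$ to $C^\infty(G)$, and:*

*(i) $\mathrm{Diff}_b^1(G)\,\mathbf J\subset\mathbf J\,\mathrm{Diff}_b^1(B)$;*

*(ii) $L_GJ_b-J_bL\in\mathbf J\,\mathrm{Diff}_b^2(B)$;*

*(iii) $\mathrm{Diff}_b^1(B)\,\mathbf J^*\subset\mathbf J^*\,\mathrm{Diff}_b^1(G)$;*

*(iv) $LJ_b^*-J_b^*L_G\in\mathbf J^*\,\mathrm{Diff}_b^2(G)$.*

*Proof.* By the chain rule, for $P\in\mathrm{Diff}_b^k(SM)$ there are smooth $b_i$ and $P_i\in\mathrm{Diff}_b^k(B)$ with
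$$P(b\,\pi^*f)=\sum b_i\,\pi^*P_if .\tag{5.2}$$

By a partition of unity, assume that $b$ is supported in a chart of one of the three types below. In each case $J_bf=\mathcal M(b'\pi^*f)$, where $b'$ is $b$ times a fixed smooth positive function.

1. Near $S\partial M$, use the coordinates $(\rho,\eta,\zeta)$. By (4.1), with $\eta=\sqrt h\,\theta$,
$$\mathcal MF(h,\zeta)=\int F\big(h(1-\theta^2),\sqrt h\,\theta,\zeta\big)\,d\sigma(\theta).$$
2. Near any other point of $\partial SM$, use coordinates $(\rho,z)$ with $z\in G^\circ$. Then $\mathcal MF(z)=\int_0^\infty F(\rho,z)\rho^\gamma d\rho$.
3. In an interior flow box $(t,z)$, we have $\mathcal MF(z)=\int F(t,z)\,dt$.

In case 1, $\mathcal MF$ is smooth and even in $\sqrt h$, hence smooth in $h$. In the other cases smoothness is clear.

*(i)* For each field $Y$ tangent to $\partial G$ we have $Y\mathcal M=\mathcal MY'$, with $Y'$ tangent to $\partial SM$. In cases 2 and 3, differentiate under the integral. In case 1, functions of $(h,\zeta)$ and the fields $\partial_\zeta$ commute with $\mathcal M$, and $h\partial_h\mathcal M=\mathcal M(\rho\partial_\rho+\frac12\eta\partial_\eta)$. Now apply (5.2).

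*(ii)* Write $\equiv$ for equality modulo $\mathbf J\,\mathrm{Diff}_b^2(B)$. In cases 1 and 2, the coordinate invariance of $\mathcal B_\rho$, the relation $[\mathcal B_\rho,b']\in\mathrm{Diff}_b^1$ and (5.2) give
$$J_bL\equiv\mathcal M\,\mathcal B_\rho\,b'\pi^* .$$

In case 1, the substitution $\rho=h(1-\theta^2)$, $\eta=\sqrt h\,\theta$ is a passage to polar coordinates in the $(\sqrt\rho,\eta)$ half-plane. It gives
$$\mathcal B_\rho-\partial_\eta^2=\mathcal B_h+h^{-1}D_\theta .$$
The last term integrates to zero against $d\sigma$. Hence $\mathcal M(\mathcal B_\rho-\partial_\eta^2)=\mathcal B_h\mathcal M$. Since $\partial_\eta$ is tangent to $\partial SM$, (5.2) and (i) yield $J_bL\equiv\mathcal B_hJ_b\equiv L_GJ_b$.

In case 2, $\rho^\gamma\mathcal B_\rho F=-4\partial_\rho(\rho^{\gamma+1}\partial_\rho F)$ integrates to zero, so $J_bL\equiv0$. In case 3, $J_bL\equiv0$ because $b$ is supported in the interior. In both cases $J_bf$ is supported in a fixed compact subset of $G^\circ$, so $L_GJ_b\equiv0$ by (i).

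*(iii)* Let $V$ be a field on $B$ with $V\rho=\phi\rho$. Since $\eta$ has nonzero fibre differential, $V$ has a lift $\widehat V$ to $SM$ with $\widehat V\eta=\frac12\phi\eta$ near $S\partial M$. By (4.1), $\widehat Vh=\phi h$ there. Elsewhere on $SM$ we have $h>0$. Hence
$$\widehat V(w^\sharp)=\sum c_i\,(Y_iw)^\sharp,$$
with $c_i\in C^\infty(SM)$ and $Y_i$ tangent to $\partial G$. The fibres of $\pi$ are closed manifolds, so fibre integration satisfies $V\pi_*=\pi_*(\widehat V+c)$ for a smooth function $c$. This proves (iii).

*(iv)* Take formal adjoints in (ii). The operators $L$ and $L_G$ are symmetric, and $\mathrm{Diff}_b^2(B)$ is closed under adjoints, with no boundary terms. Then apply (iii) twice. ∎

Combining (i), (ii) and (iv) gives
$$[L,T]\in\mathbf J^*\mathbf J\,\mathrm{Diff}_b^2(B)\qquad\text{for every }T\in\mathbf J^*\mathbf J .\tag{5.3}$$
This commutator has the same order as $LT$, but it involves only tangent derivatives, which Lemma 8 controls separately. To exploit this, write $V^{I'}L^{j'}\prec V^IL^j$ if $|I'|+2j'\le|I|+2j$ and either $j'<j$, or $j'=j$ and $|I'|<|I|$.

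**Lemma 14.** *Let $T\in\mathbf J^*\mathbf J$ and let $P$ be a monomial. Then*
$$|\langle[P,T]f,\psi\rangle|\lesssim\sum_{P'\prec P}\|P'f\|_+\|\psi\|_+ .$$

*Proof.* Let $P=V^IL^j$. Move the factors $L$ across $T$ one at a time, using (5.3), and reorder using (5.1). This gives
$$L^jT=TL^j+\sum T_iP_i .\tag{5.4}$$
Here $T_i\in\mathbf J^*\mathbf J$, and the $P_i$ are monomials of order at most $2j$ with fewer than $j$ factors $L$. Smooth coefficients have been absorbed into the $T_i$.

By Proposition 9 and repeated use of Lemma 8, every $T'\in\mathbf J^*\mathbf J$ satisfies
$$\langle V^IT'f,\psi\rangle=\langle T'V^If,\psi\rangle+\sum_{|I'|<|I|}Q_{A_{I'}}(V^{I'}f,\psi).$$
Apply this to each term of (5.4). It expresses $\langle[P,T]f,\psi\rangle$ as a finite sum of chord forms $Q_A(P'f,\psi)$ with $P'\prec P$. Lemma 6 finishes the proof. ∎

## 6. Proofs of the main results

### Proof of Theorem 1

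*Reduction.* By (4.2), $\mathbf t^{-2\beta}=\phi^2h^{-\beta}$ for some positive $\phi\in C^\infty(G)$. Replace $W$ by $\phi^\sharp W$, which is again admissible. Then
$$N=(dx/dV_g)\;T\;(\varrho/\rho)^\gamma,\qquad T=J_W^*J_W .$$
By Lemma 12, the two outer factors are isomorphisms of all our spaces. It suffices to treat $T$.

Suppose instead that $W=1$ and $\mathbf t=\mu$. The function $I_0(\varrho^\gamma f)$ is invariant under reversal of geodesics, and $I_0^\sharp$ sees only the reversal-invariant part of its argument. So we may replace $\mu^{-2\beta}$ by the mean of $|\mu|^{-2\beta}$ over the two endpoints. Near $S\partial M$ we have $\mu=-\eta\,c(\eta,\zeta)$ with $c$ smooth and positive. The mean is
$$\tfrac12h^{-\beta}\big(c(\sqrt h,\zeta)^{-2\beta}+c(-\sqrt h,\zeta)^{-2\beta}\big).$$
By Whitney's theorem it again has the form $\phi^2h^{-\beta}$, and the same reduction applies.

*Forward bounds.* By (5.4), $L^kT\in\mathbf J^*\mathbf J\,\mathcal D^{2k}$. So (4.3) and Lemma 12 show that $T:H^{2k}_+\to H^{2k}_-$ is bounded.

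Since $E$ is compact, (4.3) also shows that each $J_b$ is compact from $L^2_\gamma$ to $L^2(G,h^\beta dG)$. Hence $T$ is a compact operator on $\widetilde H^{2k}$, for every $k\ge0$.

*Solvability.* Let $\psi\in C^\infty$ and $\varepsilon>0$. Since $T\ge0$ on $L^2_\gamma$, the operator $T+\varepsilon$ is injective. By the Fredholm alternative it is bijective on every $\widetilde H^{2k}$. Thus $f_\varepsilon=(T+\varepsilon)^{-1}\psi$ is smooth, by (2.1).

For each monomial $P$, Theorem 11 gives
$$c\|Pf_\varepsilon\|_+^2\le\langle(T+\varepsilon)Pf_\varepsilon,Pf_\varepsilon\rangle=\langle P\psi,Pf_\varepsilon\rangle-\langle[P,T]f_\varepsilon,Pf_\varepsilon\rangle .$$
By Lemma 14, uniformly in $\varepsilon$,
$$\|Pf_\varepsilon\|_+\lesssim\|P\psi\|_-+\sum_{P'\prec P}\|P'f_\varepsilon\|_+ .$$
Induct along $\prec$ over the finitely many monomials of order at most $2k$, and apply Lemma 12. This gives
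$$\|f_\varepsilon\|_{H^{2k}_+}\le C_k\|\psi\|_{H^{2k}_-},\tag{6.1}$$
with $C_k$ independent of $\varepsilon$.

By (2.1) and Arzelà–Ascoli, $f_\varepsilon$ converges in $C^\infty$ along some sequence $\varepsilon\to0$. The limit solves $Tf=\psi$ and satisfies (6.1). Theorem 11 gives injectivity. This proves (a).

*All real orders.* We have shown that $T:H^s_+\to H^s_-$ and $T^{-1}:H^s_-\to H^s_+$ are bounded for $s=0,2,4,\dots$. These are weighted $\ell^2$ spaces, so interpolation gives all $s\ge0$. Both operators are symmetric on $C^\infty$, so duality gives all $s\le0$. This proves (b).

The cases listed in (c) are exactly those in which $\Lambda_{m,k}\asymp(m+1)^{-1}$. In these cases $H^s_\pm=\widetilde H^{s\mp1/2}$, and (b) applies.

Conversely, suppose that $T:\widetilde H^{-1/2}\to\widetilde H^{1/2}$ is an isomorphism. Then $L^{1/4}TL^{1/4}$ is bounded, nonnegative and invertible on $L^2_\gamma$. Therefore $\langle Tf,f\rangle\asymp\|f\|^2_{\widetilde H^{-1/2}}$, and Theorem 11 forces $\Lambda_{m,k}\asymp(m+1)^{-1}$. ∎

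### Proof of Theorem 2

Now $\beta=\frac12$. Put $\mathcal Uw=A_-(\sqrt h\,w)$, so that $\mathcal UJ_W=A_-I_W$. Near $S\partial M$ we have $\mathcal Uw=-\eta\,w(\eta^2,\zeta)$. Thus $\mathcal U$ maps $C^\infty(G)$ bijectively onto the smooth $\alpha$-odd functions on $\partial SM$. Since $\mu\asymp\sqrt h$ on $\partial_+SM$, we also have $\|\mathcal Uw\|_{L^2(\partial SM)}\asymp\|w\|$.

Conjugation by $\mathcal U$ sends $h\partial_h$, $\partial_\zeta$ and $\mathcal B_h$ to $\frac12(\eta\partial_\eta-1)$, $\partial_\zeta$ and $-\partial_\eta^2$, respectively. So it sends $\mathcal D^k(G)$ to differential operators of order at most $k$ on $\partial SM$.

Conversely, let $\Delta$ be the Laplacian of an $\alpha$-invariant metric on $\partial SM$ that is a product in $(\eta,\zeta)$ near $\eta=0$. Then $\mathcal U^{-1}\Delta\,\mathcal U\in\mathcal D^2(G)$.

Proposition 13 gives $\mathcal D^{2k}(G)\,\mathbf J\subset\mathbf J\,\mathcal D^{2k}$ and $L^k\mathbf J^*\subset\mathbf J^*\mathcal D^{2k}(G)$. Together with (4.3), Lemma 12 and the ellipticity of $\Delta$, this shows that
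$$H^s_+\xrightarrow{\ \mathcal UJ_W\ }H^s_{\rm odd}(\partial SM)\xrightarrow{\ J_W^*\mathcal U^{-1}\ }H^s_-$$
are bounded for $s=2k$. By interpolation they are bounded for all $s\ge0$.

Their composition is the isomorphism $T$. So the first map is bounded below and the second is onto. Finally, the second map is $I_W^\sharp h^{-1/2}$ up to a smooth positive factor. By (4.2), replacing $\sqrt h$ by $\mathbf t$ only changes the admissible weight. ∎

### Proof of Corollary 3

Extend matrix fields to $M_1$ by a fixed continuous linear extension operator. Solve $XR_\Phi+\Phi R_\Phi=0$ with $R_\Phi=\mathrm{Id}$ on $\partial_+SM_1$. Then $R_\Phi$ is smooth and invertible on $SM$, and depends continuously on $\Phi$ in $C^\infty$.

Define a weight acting on matrices by $WF=R_\Psi^{-1}FR_\Phi$. It satisfies $(XW)F=W(\Psi F-F\Phi)$. Up to an invertible factor, $I_W$ is therefore the X-ray transform with matrix attenuation $F\mapsto\Psi F-F\Phi$. Paternain and Salo [PS2] proved that, on a simple surface, this transform is injective on smooth functions for every smooth complex matrix attenuation depending only on $x$. So $W$ is admissible.

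Integrating $X(R_\Psi^{-1}R_\Phi)=W(\Psi-\Phi)$ gives the usual pseudo-linearization identity
$$I_W(\Psi-\Phi)=(R_\Psi\circ\alpha)^{-1}(C_\Phi-C_\Psi)R_\Phi\quad\text{on }\partial_+SM .$$
Theorem 2 with $s=0$ now gives the estimate for each pair $(\Phi,\Psi)$.

By (4.3), the constants in $\|J_Wf\|\asymp\|f\|_+$ are locally uniform in $W$ for the $C^K$ topology. Bounded subsets of $C^\infty$ have compact closure, so the constants are uniform on them. ∎
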